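\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{dsfont}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathds 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Optimal estimates for discrete maximal functions over cubes]
{Optimal dimension-free estimates for discrete maximal functions over cubes in $\mathbb Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

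\begin{abstract}
We prove that the $\ell^p(\Z^d)$ norm of the discrete Hardy--Littlewood maximal function over cubes is comparable to $p/(p-1)$, with constants independent of both $d$ and $p\in(1,\infty]$. This follows from a dimension-free $L\log L$ inequality. We also find the optimal dimension-free bound for the differences of consecutive averages. At the endpoint, we show that the weak type $(1,1)$ constant for cubes, in $\Z^d$ and in $\R^d$, lies between $c\sqrt d$ and $Cd$. This improves the lower bound $cd^{1/4}$ of Iakovlev and Str\"omberg and the upper bound $Cd\log d$ of Stein and Str\"omberg.
\end{abstract}

\maketitle

\section{Introduction}

Write $Q_N:=\{-N,\dots,N\}^d$ for $N\in\N$. The averages over cubes of a function $f:\Z^d\to\C$, and their maximal function, are
\[
\M_Nf(x):=\frac1{|Q_N|}\sum_{y\in Q_N}f(x-y),\qquad \M_*f(x):=\sup_{N\in\N}|\M_Nf(x)|.
\]
We determine the norm of $\M_*$ up to an absolute factor.

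\begin{theorem}\label{thm:maximal}
There are absolute constants $c,C>0$ such that for all $d\in\N$ and $p\in(1,\infty]$, with $p':=p/(p-1)$, we have
\begin{equation}\label{eq:main}
cp'\le\|\M_*\|_{\ell^p(\Z^d)\to\ell^p(\Z^d)}\le Cp'.
\end{equation}
\end{theorem}

The upper bound is a consequence of an estimate that goes beyond all exponents $p>1$.

\begin{theorem}\label{thm:LlogL}
There is an absolute constant $C>0$ such that for all $d\in\N$, all finite sets $E\subset\Z^d$ and all $f:\Z^d\to\C$, we have
\[
\sum_{x\in E}\M_*f(x)\le C\Big(|E|+\sum_{x\in\Z^d}|f(x)|\log(e+|f(x)|)\Big).
\]
\end{theorem}

Dimension-free bounds for $\M_*$ were obtained by Bourgain, Mirek, Stein and Wr\'obel \cite{BMSW} for $p>3/2$, and recently by Mirek, Szarek and Wr\'obel \cite{MSW} for all $p>1$, with an unspecified constant $C_p$. For cubes in $\R^d$ such bounds are due to Bourgain \cite{Bcube}. By \cite[Theorem~1]{KMPW} the upper bound in \eqref{eq:main} passes to $\R^d$, so it gives the optimal growth of the constant in Bourgain's theorem as well. For comparison, the norm of the maximal function over Euclidean balls in $\R^d$ equals $p'$ when $d=1$ and tends to $p'$ as $d\to\infty$; see \cite{Mad,CHMNW}.

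The usual route to a bound of order $p'$ is a weak type $(1,1)$ inequality, and here that route is closed. Let $W_d$ be the weak type $(1,1)$ constant of $\M_*$. Aldaz \cite{Ald} proved that its continuous analogue tends to infinity with $d$. Aubrun \cite{Aub} made this quantitative, and Iakovlev and Str\"omberg \cite{IS} obtained the lower bound $cd^{1/4}$. The upper bound $Cd\log d$ is due to Stein and Str\"omberg \cite{SS}. These results apply to $W_d$ by \cite[Theorem~1]{KMPW}. There has been much recent progress for Euclidean balls \cite{SpS,WYZ}, but for cubes these appear to be the best known bounds. We improve both.

\begin{theorem}\label{thm:weak}
There are absolute constants $c,C>0$ such that $c\sqrt d\le W_d\le Cd$ for all $d\in\N$. The same holds for the centered maximal function over cubes in $\R^d$.
\end{theorem}

We have not been able to close the gap in Theorem~\ref{thm:weak}, and we do not determine the best constants in \eqref{eq:main}.

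The main step in \cite{MSW} is the estimate $\|\M_{N+1}-\M_N\|_{\ell^p\to\ell^p}\le C_pN^{-1}$. We need its sharp form.

\begin{theorem}\label{thm:difference}
Let $p\in(1,\infty)$ and $p^*:=\max\{p,p'\}$. Then for all $N\in\N$, with absolute implied constants, we have
\[
\sup_{d\in\N}\|\M_{N+1}-\M_N\|_{\ell^p(\Z^d)\to\ell^p(\Z^d)}\simeq\min\Big\{1,\frac{p^*}{N\log p^*}\Big\}.
\]
\end{theorem}

As in \cite{MSW}, we embed the one-dimensional averages in a family that is affine in a parameter. In place of Fourier multipliers and interpolation, we show that this family consists of contractions on $\ell^q$ when the parameter lies in a complex disc of radius $c(\log q)/q$. Contractivity passes to tensor products, and Cauchy's estimates then give Theorem~\ref{thm:difference}.

To prove Theorem~\ref{thm:LlogL} we must add up the dyadic scales without any loss. We approximate the contribution of each scale by functions adapted to a filtration. Heuristically, one scale contributes an amount $R$ only with probability $e^{-cR\log R}$, and this event involves only $O(\log R)$ neighboring scales. The two logarithms cancel, which is why the factor $\log p^*$ in Theorem~\ref{thm:difference} matters. The proof of Theorem~\ref{thm:weak} is independent of the rest of the paper.

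\subsection{Notation}
We write $A\lesssim B$ if $A\le CB$ with an absolute constant $C$, and $A\simeq B$ if $A\lesssim B\lesssim A$. The letters $c,C$ denote positive absolute constants that may change from line to line. We let $\mu_N$ be the uniform probability measure on $\{-N,\dots,N\}$ and $\delta_0$ the unit mass at $0$. We set $\tau_uf(x):=f(x+u)$, and $a^{\langle s\rangle}:=|a|^{s-1}a$ for $a\in\C$. Throughout, $q\in[2,\infty)$ and function spaces are complex.

\section*{Acknowledgments}
Besides the affine family from \cite{MSW}, we borrow several known ideas. Tensorizing a complex contraction is standard in the theory of hypercontractivity; see \cite{Bec}. The order $p/\log p$ appears for Hoeffding projections in \cite{Bwalsh,Kwa}. The operators in \eqref{eq:metro} come from the Metropolis algorithm, and Step~1 in Section~\ref{sec:entropy} is a form of the Gibbs variational inequality. The lower bound in Theorem~\ref{thm:weak} builds on the lattice examples of \cite{Ald,Aub,IS}.

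\section{One-dimensional estimates}

Let $N\in\N$ and $\eps\in[0,1/2]$. We call $\rho:\Z\to(0,\infty)$ \emph{$(N,\eps)$-regular} if $\rho(x+u)\le e^{\eps|u|/N}\rho(x)$ for all $x,u\in\Z$. For an even probability measure $\nu$ on $\{-N,\dots,N\}$ define
\begin{equation}\label{eq:metro}
\nu^\rho f(x):=f(x)+\sum_u\nu(u)\min\Big\{1,\frac{\rho(x+u)}{\rho(x)}\Big\}\big(f(x+u)-f(x)\big).
\end{equation}
This is a Markov operator, symmetric with respect to $\rho$ and affine in $\nu$. For $\rho\equiv1$ it is convolution with $\nu$. Its kernel satisfies
\begin{equation}\label{eq:kernel}
\nu^\rho(x,x+u)\ge\tfrac12\nu(u),\qquad|\nu^\rho(x,x+u)-\nu(u)|\le\eps\big(\nu(u)+\delta_0(u)\big).
\end{equation}
We shall measure convexity by the function
\[
\beta(a,b):=|a|^q-|b|^q-q\operatorname{Re}\big((a-b)\overline{b^{\langle q-1\rangle}}\big),\qquad a,b\in\C,
\]
which is nonnegative and convex in $a$.

\begin{lemma}\label{lem:twopoint}
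Let $a,b,\zeta\in\C$, $A:=a^{\langle q/2\rangle}$, $B:=b^{\langle q/2\rangle}$ and $m:=\max\{|a|,|b|\}$. Then
\begin{gather}
q|b|^{q-2}|a-b|^2+|A-B|^2\lesssim\beta(a,b),\label{eq:T1}\\
m^{q/2-1}|a-b|\le2|A-B|,\qquad|a^{\langle q-1\rangle}-b^{\langle q-1\rangle}|\le2m^{q/2-1}|A-B|,\label{eq:T2}\\
\beta(b+\zeta(a-b),b)\lesssim q^2|\zeta|^2e^{2q|\zeta|}|A-B|^2.\label{eq:T3}
\end{gather}
If $|\zeta|\le1/10$, then also
\begin{equation}\label{eq:T4}
\beta(b+\zeta(a-b),b)\lesssim q^2|\zeta|^2\big(e^{3q|\zeta|}|b|^{q-2}|a-b|^2+(2/3)^q|A-B|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
By homogeneity and continuity we may take $b=1$. Write $a=re^{i\theta}$, $R:=r^{q/2}$ and $t:=1-\cos\theta$. Then
\[
\beta(a,1)=\big(r^q-1-q(r-1)\big)+qrt,\quad|a-1|^2=(r-1)^2+2rt,\quad|A-1|^2=(R-1)^2+2Rt.
\]
By Bernoulli's inequality, $r^q-1-q(r-1)$ is at least $\frac q2(r-1)^2$ and at least $(R-1)^2$. Since $Rt\le2rt+4(R-1)^2$, we get \eqref{eq:T1}.

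In \eqref{eq:T2} we may assume $r\le1$, by symmetry. Both $|a-A|$ and $|a^{\langle q-1\rangle}-A|$ are then at most $1-R\le|A-1|$, and \eqref{eq:T2} follows.

Taylor's formula gives $\beta(b+h,b)\le q^2(|b|+|h|)^{q-2}|h|^2$. For $h=\zeta(a-b)$ we have $|b|+|h|\le(1+2|\zeta|)m$, so \eqref{eq:T2} yields \eqref{eq:T3}. For \eqref{eq:T4}, use instead $|b|+|h|\le(1+3|\zeta|)|b|$ if $|a|\le2|b|$, and $|b|+|h|\le\frac23|a|$ otherwise.
\end{proof}

In the rest of this section $\rho$ is $(N,\eps)$-regular with $\eps\le1/q$, and $T:=\mu_N^\rho$. Given $f\in\ell^q(\rho)$ we put
\[
v:=Tf,\qquad F:=f^{\langle q/2\rangle},\qquad V:=v^{\langle q/2\rangle},\qquad w:=|v|^{q-2},
\]
and we write $\|\cdot\|$ for the norm of $\ell^2(\rho)$. Since $\rho$ is invariant under $T$,
\begin{equation}\label{eq:gap}
\Gamma:=\|f\|_{\ell^q(\rho)}^q-\|v\|_{\ell^q(\rho)}^q=\sum_{x,y}\rho(x)T(x,y)\beta(f(y),v(x)).
\end{equation}

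\begin{lemma}\label{lem:gap}
We have
\begin{align}
\|\tau_uF-V\|^2+\|\tau_uV-V\|^2&\lesssim e^{|u|/N}\Gamma,&&u\in\Z,\label{eq:G1}\\
G_u:=\|w^{1/2}(\tau_uf-v)\|^2&\lesssim q^{-1/3}\Gamma,&&|u|\le N.\label{eq:G2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:gap}, \eqref{eq:kernel} and \eqref{eq:T1},
\begin{equation}\label{eq:G0}
\frac1N\sum_{|u|\le N}\big(qG_u+\|\tau_uF-V\|^2\big)\lesssim\Gamma.
\end{equation}
Note that $\tau_u$ has norm at most $e^{|u|/(4N)}$ on $\ell^2(\rho)$. For $|u|\le N$, average the inequality $\|\tau_uF-F\|\le\|\tau_uF-\tau_yV\|+\|\tau_yV-F\|$ over those $y$ with $|y|\le N$ and $|u-y|\le N$. By \eqref{eq:G0} this gives $\|\tau_uF-F\|^2\lesssim\Gamma$, and then also $\|F-V\|^2\lesssim\Gamma$. Splitting a general $u$ into steps of length at most $N$ proves \eqref{eq:G1}.

We turn to \eqref{eq:G2}. For bounded $q$ it follows from \eqref{eq:T2} and \eqref{eq:G1}, and for $N\le q^{1/3}$ it follows from \eqref{eq:G0}. So let $\eta:=q^{-1/3}$ be small and $\eta N\ge1$. By reflection we may assume $0\le u\le N$. Set
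\[
H(x):=\{x'\in\Z:x<x'\le x+N,\ |V(x')|^2\ge\eta|V(x)|^2\},
\]
and call $x$ \emph{good} if $|H(x)|\ge\eta N$, and \emph{bad} otherwise.

For $x'\in H(x)$ and $x\le y\le x+N$ we have $w(x)\le w(x')/\eta$, so $w(x)|f(x+u)-v(x)|^2$ is at most
\[
3\eta^{-1}\big(w(x')|f(x+u)-v(x')|^2+w(x')|f(y)-v(x')|^2+w(x)|f(y)-v(x)|^2\big).
\]
In each term the two points are at distance at most $N$. Averaging over $x'$ and $y$ and using \eqref{eq:G0}, we see that the good points contribute $O(\eta^{-2}\Gamma/q)=O(\eta\Gamma)$ to $G_u$.

Distinguishing whether or not $|f(x+u)|\le2|v(x)|$, we find
\[
w(x)|f(x+u)-v(x)|^2\lesssim|V(x)|^2+2^{-q}|F(x+u)-V(x)|^2.
\]
By \eqref{eq:G1} it remains to show that $\sum_{x\text{ bad}}\rho(x)|V(x)|^2\lesssim\eta\Gamma$. Partition $\Z$ into intervals $I$ of $N$ integers, let $I^*$ be the $N$-neighborhood of $I$, and put
\[
\Theta_I:=N^{-2}\sum_{x',y\in I^*}|F(y)-V(x')|^2.
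\]
Then $\sum_IN\Theta_I\max_I\rho\lesssim\Gamma$ by \eqref{eq:G1}. Let $x\in I$ be bad. Jensen's inequality and \eqref{eq:kernel} give
\[
|V(x)|^2\le\frac1{2N+1}\sum_{|y-x|\le N}|F(y)|^2+\eps|F(x)|^2.
\]
At least $N/2$ points $x'\in I^*$ satisfy $|V(x')|^2<\eta|V(x)|^2$. Compare $F(y)$ with $V(x')$ and average over these points, and compare $F(x)$ with $V(x)$. After absorbing the term $2(\eta+\eps)|V(x)|^2$, we obtain
\[
|V(x)|^2\le C_1\max\{\Theta_I,\eps|F(x)-V(x)|^2\}
\]
with an absolute constant $C_1$. The bad points at which the second entry is the larger contribute $O(\eps\Gamma)$. Let $B_I$ be the set of the remaining bad points of $I$. Among the points of $B_I$ with $|V|^2\ge\eta C_1\Theta_I$, all but the leftmost one, $x_0$ say, belong to $H(x_0)$. Hence there are at most $2\eta N$ of them. It follows that $\sum_{B_I}|V|^2\le3\eta NC_1\Theta_I$, and summing over $I$ finishes the proof.
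\end{proof}

In the next two propositions, $Y$ is a $\Z$-valued function with distribution $\rho$ on a $\sigma$-finite measure space $\Omega$, and $\E$ is the integral over $\Omega$. With $g:=v^{\langle q-1\rangle}$, we have for $h\in L^q(\Omega)$ and $z\in\C$ the identity
\begin{equation}\label{eq:expand}
\E|v(Y)+zh|^q=\|f\|_{\ell^q(\rho)}^q-\Gamma+q\operatorname{Re}\big(z\,\E[h\,\overline{g(Y)}]\big)+\E\beta(v(Y)+zh,v(Y)).
\end{equation}

\begin{proposition}\label{prop:perturb}
Let $\sigma$ be a probability measure on $\{-N,\dots,N\}$, and let $Sf:=\sum_us_uf(Y+u)$, where $s_u:\Omega\to\R$ satisfy $|s_u|\le\sigma(u)$ and $\sum_us_u=0$. Assume that $\bar s(x,y):=\E[s_{y-x}\ind_{\{Y=x\}}]$ is symmetric. Then $f\mapsto Tf(Y)+zSf$ is a contraction from $\ell^q(\rho)$ to $L^q(\Omega)$ for all complex $|z|\le c(\log q)/q$.
\end{proposition}

\begin{proof}
We use \eqref{eq:expand} with $h=Sf$. Since $\bar s$ is symmetric and its rows sum to zero,
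\[
\E[h\,\overline{g(Y)}]=-\frac12\sum_{x,y}\bar s(x,y)(f(y)-f(x))\overline{(g(y)-g(x))}.
\]
At the cost of a factor $2$ we may keep only the pairs with $|v(y)|\le|v(x)|$. Then \eqref{eq:T2} and Lemma~\ref{lem:gap} give
\[
|\E[h\,\overline{g(Y)}]|\lesssim\sum_u\sigma(u)\big(G_u^{1/2}+G_0^{1/2}\big)\|\tau_uV-V\|\lesssim q^{-1/6}\Gamma.
\]
Next, $v(Y)+zh$ is the $\sigma$-average of the numbers $v(Y)+\zeta_u(f(Y+u)-v(Y))$, where $\zeta_u:=zs_u/\sigma(u)$ satisfies $|\zeta_u|\le|z|$. By convexity, \eqref{eq:T4} and Lemma~\ref{lem:gap}, the last term in \eqref{eq:expand} is $O(q^2|z|^2e^{3q|z|}q^{-1/3}\Gamma)$. If $q|z|\le c\log q$ with $c$ small enough, the last two terms in \eqref{eq:expand} add up to at most $\Gamma$.
\end{proof}

\begin{proposition}\label{prop:pair}
Let $\Omega$ be a probability space and let $\eps\le\delta\le1/2$. Let $(Y,Y')$ be an exchangeable pair such that $\PP(Y'=x+u\mid Y=x)\le P_u$ for all $x,u$, where $\sum_uP_ue^{|u|/(\delta N)}\lesssim1$. Then $f\mapsto Tf(Y)+z(Tf(Y')-Tf(Y))$ is a contraction from $\ell^q(\rho)$ to $L^q(\Omega)$ for all complex $|z|\le c/(q\delta)$.
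\end{proposition}

\begin{proof}
Put $t_u:=|u|/(\delta N)$ and write
\[
v(x+u)-v(x)=\sum_y\big(T(x+u,x+y)-T(x,x+y)\big)\big(f(x+y)-v(x)\big).
\]
By \eqref{eq:kernel}, the coefficients are bounded in modulus by a function $K_u(y)$ that does not depend on $x$, is supported in $|y|\le N+|u|$, and has sum at most $|u|/N+4\eps\le4\delta(1+t_u)$. On its support $e^{|y|/N}\lesssim e^{t_u/2}$.

We use \eqref{eq:expand} with $h=v(Y')-v(Y)$. Symmetrizing as in the previous proof, and applying \eqref{eq:T2} and \eqref{eq:G1}, we get
\[
|\E[h\,\overline{g(Y)}]|\lesssim\sum_{u,y}P_uK_u(y)\|\tau_yF-V\|\,\|\tau_uV-V\|\lesssim\delta\Gamma\sum_uP_u(1+t_u)e^{t_u/2}\lesssim\delta\Gamma.
\]
Let $\theta:=q\delta|z|\le1/32$. By convexity with weights proportional to $K_u$, and by \eqref{eq:T3} and \eqref{eq:G1}, the last term in \eqref{eq:expand} is at most
\[
C\theta^2\Gamma\sum_uP_u(1+t_u)^2e^{8\theta(1+t_u)+t_u/2}\lesssim\theta^2\Gamma.
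\]
So the last two terms in \eqref{eq:expand} add up to at most $\Gamma$ when $\theta$ is small enough.
\end{proof}

\section{Dimension-free difference estimates}

Suppose that for $1\le j\le d$ and $|z|\le r$ the operator $T_j+zS_j$ is a contraction from $\ell^q(\rho_j)$ to $L^q(\Omega_j)$. By Fubini's theorem the polynomial $\Phi(z):=\bigotimes_j(T_j+zS_j)$ has norm at most $1$ for $|z|\le r$. The Schwarz lemma and Cauchy's estimates give
\begin{align}
\|\Phi(z)-\Phi(0)\|&\le2|z|/r&&\text{whenever }\|\Phi(z)\|\le1,\label{eq:schwarz}\\
\|\Phi(z)-\Phi(0)-z\Phi'(0)\|&\le2|z|^2/r^2&&\text{for }|z|\le r/2.\label{eq:cauchy}
\end{align}
For $|z|>r$, inequality \eqref{eq:schwarz} is trivial. For a product weight $\rho=\rho_1\otimes\dots\otimes\rho_d$ we write $\M_n^\rho:=\bigotimes_j\mu_n^{\rho_j}$.

\begin{proposition}\label{prop:difference}
Let $1\le n'<n$ and $h:=2(n-n')/(2n'+1)$, and let each $\rho_j$ be $(n,1/q)$-regular. Then
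\begin{equation}\label{eq:diff}
\|\M_{n'}^\rho-\M_n^\rho\|_{\ell^q(\rho)\to\ell^q(\rho)}\lesssim hq/\log q.
\end{equation}
If $h\le s\le c/q$, there is an operator $R$ of norm $O(hsq^2)$ on $\ell^q(\rho)$ such that
\begin{equation}\label{eq:onesided}
\M_{n'}^\rho\phi\le(1+h/s)\M_n^\rho\phi+R\phi\qquad\text{for all }0\le\phi\in\ell^q(\rho).
\end{equation}
\end{proposition}

\begin{proof}
Let $\nu$ be the uniform probability measure on $\{u:n'<|u|\le n\}$, so that $\mu_{n'}=\mu_n-h(\nu-\mu_n)$. Put
\[
\Phi(z):=\bigotimes_{j=1}^d\big(\mu_n^{\rho_j}+z(\nu^{\rho_j}-\mu_n^{\rho_j})\big).
\]
Then $\Phi(0)=\M_n^\rho$ and $\Phi(-h)=\M_{n'}^\rho$. Proposition~\ref{prop:perturb} applies with $\Omega=\Z$, $S=\frac13(\nu^{\rho_j}-\mu_n^{\rho_j})$ and $\sigma=\frac13(\nu+\mu_n+\delta_0)$. So we may take $r\simeq(\log q)/q$, and \eqref{eq:schwarz} gives \eqref{eq:diff}.

By \eqref{eq:cauchy} at the points $-h$ and $s$,
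\[
\Phi(-h)-\Phi(0)=\frac hs\big(\Phi(0)-\Phi(s)\big)+R,\qquad\|R\|\lesssim(h^2+hs)q^2.
\]
Since $0\le s\le1$, the operator $\Phi(s)$ is positive, and \eqref{eq:onesided} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:difference}]
By duality the norm is the same for $p$ and $p'$. Put $q:=p^*$. The upper bound follows from \eqref{eq:diff} with $\rho\equiv1$ and from the trivial bound $2$.

For the lower bound take $p=q'$, $d:=\lceil q/\log q\rceil$, $L:=\lfloor N/d\rfloor$ and $f:=\ind_{Q_L}$. On $Q_{N-L}$ we have
\[
(\M_N-\M_{N+1})f=|Q_L|\big(|Q_N|^{-1}-|Q_{N+1}|^{-1}\big)\gtrsim\min\{1,d/N\}|Q_L|/|Q_N|.
\]
Moreover, $|Q_{N-L}|\gtrsim|Q_N|$ and $|Q_N|/|Q_L|\le(3d)^d$. So the norm is at least $c\min\{1,d/N\}(3d)^{-d/q}$, and $(3d)^{d/q}\lesssim1$.
\end{proof}

\section{An entropy lemma}\label{sec:entropy}

Let $(\F_l)_{l\in\Z}$ be a decreasing sequence of $\sigma$-finite $\sigma$-algebras on a measure space, equal to the full $\sigma$-algebra for $l\le0$. Write $\E_l$ for the conditional expectation given $\F_l$. Let $\phi_k$ be nonnegative integrable functions, indexed by finitely many $k\ge0$, with $\phi:=\sum_k\phi_k\le1$.

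For $m\ge2$ let $A_{k,m}$ be $\F_{k-2m}$-measurable with $0\le A_{k,m}\le2^m$, and put $D_{k,m}:=A_{k,m+1}-A_{k,m}$. Suppose that, with $b:=k+2m$ and an absolute constant $C_0$,
\begin{align}
\E_bA_{k,m}&=\E_b\phi_k,\label{eq:H1}\\
\E_bA_{k,m}^q&\le(C_0q/\log q)^q\,\E_b\phi_k,&&2\le q\le4^m,\label{eq:H2}\\
\E_{b+2}D_{k,m}^2&\le C_02^{-m}\,\E_{b+2}\phi_k,\label{eq:H3}\\
\E_{b+2}(D_{k,m})_+^q&\le(C_0q^22^{-m/2})^q\,\E_{b+2}\phi_k,&&2\le q\le2^{m/8}.\label{eq:H4}
\end{align}

\begin{proposition}\label{prop:entropy}
For every bounded integrable $f\ge0$ and every $M\ge2$ we have
\[
\int f\sum_kA_{k,M}\lesssim\K:=\int\phi+\int f\log(e+f).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: an entropy inequality.} Let $g:=1+f$, $g_l:=\E_lg$ and $g^*:=\sup_lg_l$. Doob's weak type inequality gives $\int(g^*-3)_+\lesssim\int f\log(e+f)$. Hence $\int g^*\phi\lesssim\K$.

Put $\kappa(x,y):=x\log(x/y)-x+y\ge0$ and $e_l:=\int\kappa(g_l,g_{l+1})$. For $l<l'$ we have
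\[
\int\kappa(g_l,g_{l'})=\int\kappa(g_l,1)-\int\kappa(g_{l'},1)=e_l+\dots+e_{l'-1}.
\]
In particular $\sum_le_l\le\int\kappa(g,1)\le\K$.

Let $L\in\N$, and let $X_k$ be bounded, integrable and $\F_{k-L}$-measurable. We claim that
\begin{equation}\label{eq:gibbs}
\E_{k+L}(e^{X_k}-1)\le C\,\E_{k+L}\phi_k\ \text{ for all }k\quad\Longrightarrow\quad\sum_k\int gX_k\le C'L\K.
\end{equation}
Indeed, Young's inequality $xt\le y(e^t-1)+\kappa(x,y)$ gives
\[
\int gX_k=\int g_{k-L}X_k\le C\int g_{k+L}\phi_k+\sum_{l=k-L}^{k+L-1}e_l,
\]
and it remains to sum over $k$.

\smallskip
\emph{Step 2: a decomposition.} Let $\widetilde D_{k,m}$ be the point of $[-2^{-m/4},2^{-m/4}]$ nearest to $D_{k,m}$. Let $m_k\in\{2,\dots,M\}$ be the least index such that $D_{k,m}\le2^{-m/4}$ for all $m_k\le m<M$. Put $B_k:=A_{k,m_k}$ if $A_{k,m_k}>2^{m_k/16}$, and $B_k:=0$ otherwise. Then
\begin{equation}\label{eq:decomp}
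A_{k,M}\le A_{k,2}+\sum_{m=2}^{M-1}\widetilde D_{k,m}+C\sum_{m=2}^{M-1}2^{m/16}\ind_{\{D_{k,m}>2^{-m/4}\}}+B_k.
\end{equation}
To see this, note that $A_{k,M}\le A_{k,m_k}+\sum_{m_k\le m<M}\widetilde D_{k,m}$, which suffices if $m_k=2$. If $m_k>2$, the indicator with $m=m_k-1$ equals $1$, the omitted terms $\widetilde D_{k,m}$ add up to $O(1)$, and $A_{k,m_k}\le2^{m_k/16}+B_k$.

We multiply \eqref{eq:decomp} by $g$, integrate, and sum over $k$. The first term contributes at most $C\K$, by \eqref{eq:gibbs} with $X_k=A_{k,2}$ and \eqref{eq:H1}.

For the second term take $X_k=2^{m/4}\widetilde D_{k,m}$ and $L=2m+2$. Then $e^{X_k}-1\le2^{m/4}D_{k,m}+2^{m/2}D_{k,m}^2$. Since $\E_{k+L}D_{k,m}=0$ by \eqref{eq:H1}, we may apply \eqref{eq:gibbs} by \eqref{eq:H3}. The contribution is at most $C\sum_mm2^{-m/4}\K$.

For the third term, use Chebyshev's inequality and \eqref{eq:H4} with $q=c2^{m/8}$, or \eqref{eq:H3} if this number is less than $2$. For small $c$ we get
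\[
\E_{k+2m+2}\ind_{\{D_{k,m}>2^{-m/4}\}}\lesssim e^{-c2^{m/8}}\E_{k+2m+2}\phi_k.
\]
Thus \eqref{eq:gibbs} applies to $X_k=c2^{m/8}\ind_{\{D_{k,m}>2^{-m/4}\}}$, and the contribution is at most $C\sum_mm2^{-m/16}\K$.

\smallskip
\emph{Step 3: the large values.} It remains to bound $\sum_k\int gB_k$. If $B_k>0$, then $2^{r-1}<B_k\le2^r$ for some $r\in\N$. Then $m_k<16r$, so we are in the $\F_{k-32r}$-measurable set
\[
\Omega_{k,r}:=\bigcup_{2\le m<16r}\{A_{k,m}>2^{r-1}\}.
\]
Only indices $m\ge r$ occur in this union. So for large $r$ we may use Chebyshev's inequality and \eqref{eq:H2} with $q=2c_1r2^r\le4^m$, where $c_1\in(0,1/2)$ is a small absolute constant. For bounded $r$ we use \eqref{eq:H1}. We obtain
\[
\E_{k+32r}\ind_{\Omega_{k,r}}\lesssim re^{-2c_1r2^r}\E_{k+32r}\phi_k.
\]
Let $\Omega'_{k,r}$ be the part of $\Omega_{k,r}$ on which $g_{k-32r}\le e^{c_1r2^r}g_{k+32r}$. It is $\F_{k-32r}$-measurable, and therefore
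\begin{equation}\label{eq:rare}
\sum_{k,r}2^r\int g\ind_{\Omega'_{k,r}}\le\sum_{k,r}2^re^{c_1r2^r}\int g_{k+32r}\ind_{\Omega_{k,r}}\lesssim\int g^*\phi\lesssim\K.
\end{equation}

Now consider a point outside $\Omega'_{k,r}$ at which $2^{r-1}<B_k\le2^r$. Put $\lambda_l:=\log(g_l/g_{l+1})$ and $c_2:=c_1/128$. The $64r$ numbers $\lambda_l$ with $k-32r\le l<k+32r$ add up to more than $c_1r2^r$, and those not exceeding $c_22^r$ account for at most half of this amount. Hence
\[
2^r\lesssim\sum_{|l-k|\le32r}\min\{\lambda_l/r,2^r\}\ind_{\{\lambda_l>c_22^r\}}.
\]
If $\lambda>c_22^r$, then $r\lesssim\log(e+\lambda)$. Also $\min\{\lambda/r,2^r\}\lesssim\lambda/\log(e+\lambda)$, as one sees by distinguishing whether or not $4^r\ge\lambda$. So at every point
\[
B_k\le\sum_r2^r\ind_{\Omega'_{k,r}}+C\sum_{l:\,\lambda_l>c_2}\frac{\lambda_l}{\log(e+\lambda_l)}\ind_{\{|k-l|\le C\log(e+\lambda_l)\}}.
\]
The sum over $k$ of the last term is at most $C\sum_l\lambda_l\ind_{\{\lambda_l>c_2\}}$. Finally, $\kappa(g_l,g_{l+1})=g_l(\lambda_l-1+e^{-\lambda_l})$, whence
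\[
\int g\lambda_l\ind_{\{\lambda_l>c_2\}}=\int g_l\lambda_l\ind_{\{\lambda_l>c_2\}}\lesssim e_l.
\]
Together with \eqref{eq:rare}, this gives $\sum_k\int gB_k\lesssim\K$.
\end{proof}

\section{Proof of the maximal estimates from Theorems \ref{thm:maximal} and \ref{thm:LlogL}}

\begin{proof}[Proof of Theorem~\ref{thm:LlogL}]
We may assume that $f$ is nonnegative and finitely supported. By linearization and duality it suffices to prove, for every partition of $E$ into sets $E_N$, $N\in\N$, that
\begin{equation}\label{eq:dual}
\sum_{x}f(x)\sum_N\M_N\ind_{E_N}(x)\lesssim|E|+\sum_xf(x)\log(e+f(x)).
\end{equation}

\emph{The filtration.} Let $\gamma_i$ be the probability measure on $\Z$ proportional to $e^{-|u|2^{-i}}$, and put $\pi_l:=\gamma_1*\dots*\gamma_l$. Let $\xi_1,\xi_2,\dots$ be independent random vectors, where $\xi_i$ has law $\gamma_i^{\otimes d}$. We work on the product of their probability space with $\Z^d$, the latter with counting measure, and we let $Y$ be the projection onto $\Z^d$. Set
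\[
Z_l:=Y+\xi_1+\dots+\xi_l,\qquad\F_l:=\sigma(Z_l,Z_{l+1},\dots),
\]
with $Z_l:=Y$ for $l\le0$.

Counting measure is translation invariant. So, conditionally on $\F_b$, the vectors $\xi_1,\dots,\xi_b$ keep their joint law and $Y=Z_b-\xi_1-\dots-\xi_b$. In particular the $d$ coordinates are conditionally independent, and $Y$ has conditional law
\[
\rho_b:=\bigotimes_{j=1}^d\rho_{b,j},\qquad\rho_{b,j}:=\pi_b(Z_{b,j}-\cdot).
\]
Since $\gamma_b(x+u)\le e^{|u|2^{-b}}\gamma_b(x)$, the weights $\rho_{k+2m,j}$ are $(n,4^{-m})$-regular for all $n\le2^k$. We write $\|X\|_{q,b}:=(\E_b|X|^q)^{1/q}$.

\smallskip
\emph{The approximations.} Fix $k\ge0$, let $N$ range over the integers in $(2^{k-1},2^k]$, and put $\phi_k:=\sum_N\ind_{E_N}(Y)$. For $m\ge2$ let $N(m)$ be the least multiple of $2^{\max\{k-m,0\}}$ that is at least $N$. It takes at most $2^m$ values, all in $(2^{k-1},2^k]$. With $a:=k-2m$ and $b:=k+2m$, define
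\[
U_{k,m}:=\sum_N\M_{N(m)}^{\rho_b}\ind_{E_N}(Y),\qquad U'_{k,m}:=\sum_N\M_{N(m)}^{\rho_{b+2}}\ind_{E_N}(Y),\qquad A_{k,m}:=\E_aU_{k,m}.
\]
Grouping the terms according to the value of $N(m)$ shows that $0\le A_{k,m}\le2^m$. Since $\M_n^{\rho_b}$ preserves $\rho_b$, we have \eqref{eq:H1}. We claim that for $2\le q\le4^m$,
\begin{align}
\|U_{k,m}\|_{q,b}\lesssim\frac q{\log q}\|\phi_k\|_{q,b},\qquad\|U'_{k,m}\|_{q,b+2}&\lesssim\frac q{\log q}\|\phi_k\|_{q,b+2},\label{eq:U1}\\
\|U_{k,m}-U'_{k,m}\|_{q,b+2}&\lesssim q2^{-m}\|\phi_k\|_{q,b+2},\label{eq:U2}\\
\|U_{k,m}-A_{k,m}\|_{q,b}&\lesssim q2^{-m}\|\phi_k\|_{q,b}.\label{eq:U3}
\end{align}

To prove \eqref{eq:U1}, sum by parts:
\[
U_{k,m}=\M_{2^k}^{\rho_b}\Big(\sum_N\ind_{E_N}\Big)(Y)+\sum_{2^{k-1}<n<2^k}(\M_n^{\rho_b}-\M_{n+1}^{\rho_b})\Big(\sum_{N(m)\le n}\ind_{E_N}\Big)(Y).
\]
Now apply \eqref{eq:diff} to each difference. The same argument applies to $U'_{k,m}$.

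For \eqref{eq:U2} and \eqref{eq:U3} it suffices to show that each of the at most $2^m$ values $n$ of $N(m)$ contributes an operator of norm $O(q4^{-m})$.

For \eqref{eq:U2}, condition on $\F_{b+2}$. In the $j$-th coordinate apply Proposition~\ref{prop:perturb} on the probability space of $(Y_j,Z_{b,j})$, with
\[
T=\mu_n^{\rho_{b+2,j}},\qquad Sf=4^{m-1}\big(\mu_n^{\rho_{b,j}}-\mu_n^{\rho_{b+2,j}}\big)f(Y_j),\qquad\sigma=\tfrac12(\mu_n+\delta_0).
\]
The size condition follows from \eqref{eq:kernel}. The symmetry condition holds because $\rho_{b,j}(x)\mu_n^{\rho_{b,j}}(x,y)$ is symmetric for each value of $Z_{b,j}$, and likewise with $b+2$ in place of $b$. The required bound is \eqref{eq:schwarz} at $z=4^{1-m}$.

In \eqref{eq:U3} we may assume $a\ge1$, since otherwise the left side vanishes. Let $Y'$ be a copy of $Y$ that is conditionally independent of it given $\F_a$. By Jensen's inequality it suffices to bound the change in $U_{k,m}$ when $Y$ is replaced by $Y'$. Conditionally on $\F_b$, the pairs $(Y_j,Y'_j)$ are independent and exchangeable. Put $\pi_{a,b}:=\gamma_{a+1}*\dots*\gamma_b$. Independence gives $\sum_t\pi_a(t)e^{|t|2^{-a-1}}\lesssim1$. Moreover, $\pi_{a,b}(y-t)\le e^{|t|2^{-b}}\pi_{a,b}(y)$ for all $y,t$, and consequently $\pi_b=\pi_a*\pi_{a,b}\gtrsim\pi_{a,b}$. Hence, given $Z_{b,j}-Y_j=y$, the probability that $Z_{a,j}-Y_j=t$ equals
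\[
\pi_a(t)\pi_{a,b}(y-t)/\pi_b(y)\lesssim\pi_a(t)e^{|t|2^{-b}}.
\]
So Proposition~\ref{prop:pair} applies with $P_u=C\sum_t\pi_a(t)e^{|t|2^{-b}}\pi_a(t-u)$ and $\delta=8\cdot4^{-m}$, because $\delta n\ge2^{a+2}$. The required bound is \eqref{eq:schwarz} at $z=1$.

\smallskip
\emph{The remaining hypotheses.} Inequality \eqref{eq:H2} follows from \eqref{eq:U1} and Jensen's inequality. By \eqref{eq:U2} and \eqref{eq:U3}, the function $D_{k,m}$ differs by $O(q2^{-m}\|\phi_k\|_{q,b+2})$ in the norm $\|\cdot\|_{q,b+2}$ from
\[
U_{k,m+1}-U'_{k,m}=\sum_{n}\big(\M_n^{\rho_{b+2}}-\M_{n(m)}^{\rho_{b+2}}\big)\psi_n(Y),\qquad\psi_n:=\sum_{N(m+1)=n}\ind_{E_N}.
\]
There are at most $2^{m+1}$ nonzero terms, and for each of them the parameter $h$ of Proposition~\ref{prop:difference} is at most $2^{-m}$. The $\psi_n$ have disjoint supports, so \eqref{eq:diff} and the Cauchy--Schwarz inequality give
\[
\|U_{k,m+1}-U'_{k,m}\|_{2,b+2}\lesssim2^{-m}\sum_n\|\psi_n(Y)\|_{2,b+2}\lesssim2^{-m/2}\|\phi_k\|_{2,b+2}.
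\]
This proves \eqref{eq:H3}. If $m$ is large and $q\le2^{m/8}$, then \eqref{eq:onesided} with $s=2^{-m/2}$ and \eqref{eq:U1} give
\begin{align*}
\|(U_{k,m+1}-U'_{k,m})_+\|_{q,b+2}&\lesssim2^{-m/2}\|U'_{k,m}\|_{q,b+2}+2^m2^{-3m/2}q^2\|\phi_k\|_{q,b+2}\\
&\lesssim q^22^{-m/2}\|\phi_k\|_{q,b+2}.
\end{align*}
This proves \eqref{eq:H4} for large $m$. For bounded $m$ it follows from \eqref{eq:H2}.

We may now apply Proposition~\ref{prop:entropy} to $f(Y)$. For $M\ge k$ we have $N(M)=N$ and $A_{k,M}=U_{k,M}$. By \eqref{eq:kernel}, $A_{k,M}$ converges pointwise to $\sum_{2^{k-1}<N\le2^k}\M_N\ind_{E_N}(Y)$ as $M\to\infty$. Fatou's lemma gives \eqref{eq:dual}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maximal}]
Let $p<\infty$, let $f\ge0$ be finitely supported, and let $K-1$ be the constant in Theorem~\ref{thm:LlogL}. For $\lambda>0$ we have $\M_*f\le\lambda+\M_*(f\ind_{\{f>\lambda\}})$. Applying Theorem~\ref{thm:LlogL} to $\lambda^{-1}f\ind_{\{f>\lambda\}}$ and the finite set $E=\{\M_*f>K\lambda\}$, we obtain
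\[
\sum_x(\M_*f(x)-K\lambda)_+\le K\sum_{x:\,f(x)>\lambda}f(x)\log(e+f(x)/\lambda).
\]
Multiply by $\lambda^{p-2}$ and integrate over $\lambda>0$. This gives
\[
\frac{K^{1-p}}{p(p-1)}\|\M_*f\|_{\ell^p}^p\le K\Big(\frac2{p-1}+\frac1{(p-1)^2}\Big)\|f\|_{\ell^p}^p.
\]
Hence $\|\M_*\|_{\ell^p\to\ell^p}\le K(2pp')^{1/p}\lesssim p'$. The case $p=\infty$ is trivial.

The norm is always at least $1$, which gives the lower bound for $p\ge2$. For $p<2$, test on the indicator of $\{0\}\times\{-R,\dots,R\}^{d-1}$ and let $R\to\infty$. We get
\[
\|\M_*\|_{\ell^p\to\ell^p}^p\ge\sum_{n\ge1}(2n+1)^{-p}\ge\frac1{6(p-1)}.
\]
Since $(p-1)^{-1/p}\gtrsim p'$, the proof is complete.
\end{proof}

\section{Proof of the weak type estimates from Theorem \ref{thm:weak}}

Let $M_*$ be the centered maximal function over open cubes in $\R^d$, and let $W_d'$ be its weak type $(1,1)$ constant. By \cite[Theorem~1]{KMPW}, $W_d'$ equals the weak type $(1,1)$ constant of $f\mapsto\max\{|f|,\M_*f\}$. Thus $1\le W_d\le W_d'\le W_d+1$. It therefore suffices to estimate $W_d'$, and we may assume that $d$ is large.

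\subsection{The lower bound}
By mollification, the weak type inequality extends to finite measures with the same constant. For $1\le t\le5/4$ put
\[
n(t):=\Big\lfloor\frac{d(1+\log t)}{2\log2}\Big\rfloor,\qquad n:=n(5/4)\le\frac{9d}{10},\qquad k:=d-n.
\]
Choose $\ell_1,\dots,\ell_n\in[1,5/4]$ so that $|\{j:\ell_j\le t\}|=n(t)$ for all such $t$. Let $\Lambda:=\prod_j\ell_j\Z\subset\R^n$, let $\Pi$ be a period cell of $\Lambda$, and let $\nu$ be counting measure on $\{0\}\times\Lambda\subset\R^k\times\R^n$.

For $1\le s\le5/4$ let $N_s(y)$ be the number of points of $\Lambda$ in $y+[-s/2,s/2]^n$. If $x\in\R^k$ and $2|x|_\infty=s$, then $M_*\nu(x,y)\ge s^{-d}N_s(y)$, and this uses only cubes of side less than $2$. The volume of $\{x:2|x|_\infty\le s\}$ is $s^k$. Truncating $\Lambda$ to large boxes and passing to the limit, we obtain for every $\lambda>0$
\[
W_d'\ge\lambda\int_1^{5/4}ks^{k-1}\big|\{y\in\Pi:\lambda<s^{-d}N_s(y)\le2\lambda\}\big|\,ds.
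\]
Let $\PP_s$ be the uniform probability measure on $[-s/2,s/2]^n$. For $\Lambda$-periodic $h$ we have $s^n\int h\,d\PP_s=\int_\Pi N_sh$. Consequently,
\begin{equation}\label{eq:lower}
W_d'\ge\frac k2\int_1^{5/4}\PP_s\big(\lambda<s^{-d}N_s\le2\lambda\big)\frac{ds}s.
\end{equation}
Under $\PP_s$, the variable $\log_2N_s$ is a sum of $n$ independent Bernoulli variables with means $2(1-\ell_j/s)_+$. Its variance is at most $d$, and by the choice of the $\ell_j$ its mean is
\[
2\sum_{j=1}^n(1-\ell_j/s)_+=\frac2s\int_1^sn(t)\,dt=d\log_2s+O(1).
\]
By Chebyshev's inequality, $|\log_2(s^{-d}N_s)|\le C\sqrt d$ with $\PP_s$-probability at least $1/2$, for every $s\in[1,5/4]$. Summing \eqref{eq:lower} over $\lambda=2^i$ with $|i|\le C\sqrt d+1$ gives $\sqrt d\,W_d'\gtrsim k\gtrsim d$, as required.

\subsection{The upper bound}
Let $0\le f\in L^1(\R^d)$, and let $g_\tau(x)$ be the average of $f$ over the cube of side $e^\tau$ centered at $x$. We use the maximal inequality of Lindenstrauss \cite{Lin} (see also \cite{NT}) in the following form. If $K_1\subset K_2\subset\dots$ are centered cubes with $|K_i+K_{i-1}|\le e|K_i|$ for all $i$, then the maximal function of the averages over the $K_i$ has weak type $(1,1)$ with an absolute constant. Since $(1+1/d)^d\le e$, it follows that
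\begin{equation}\label{eq:lin}
\big|\big\{\sup_{i\in\Z}g_{\tau+i\log d}>1/2\big\}\big|\lesssim\|f\|_{L^1},\qquad\tau\in\R.
\end{equation}
Put $F_\tau:=\min\{g_\tau,1\}$ and
\[
\mathcal E(x):=\sum_{n\in\{3,5,7\}}\int_\R|F_{\tau+\log n}(x)-F_\tau(x)|^2\,d\tau.
\]

\begin{lemma}\label{lem:energy}
We have $\int_{\R^d}\mathcal E\lesssim\|f\|_{L^1}$.
\end{lemma}

\begin{proof}
Fix $n\in\{3,5,7\}$ and $\tau\in\R$, and put $\tau':=\tau+\log n$. A cube is tiled by $n^d$ cubes of $1/n$ times its side. Hence $g_{\tau'}=Pg_\tau$, where $P$ is convolution with the uniform probability measure $\sigma$ on $e^\tau Q_{(n-1)/2}$. The multiplier of $P$ is a product of factors $\sin(n\theta)/(n\sin\theta)$. Such a factor is negative only if $|\sin\theta|\ge\sin(\pi/n)\ge2/n$. So the multiplier takes values in $[-1/2,1]$, and $(I-P)^2\le3(I-P^2)$ on $L^2(\R^d)$.

Let $\Psi(t):=t^2$ for $0\le t\le1$ and $\Psi(t):=2t-1$ for $t\ge1$. Then
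\[
\Psi(s)-\Psi(t)-\Psi'(t)(s-t)\ge(\min\{s,1\}-\min\{t,1\})^2.
\]
Therefore
\begin{align*}
\int\Psi(g_\tau)-\int\Psi(g_{\tau'})&\ge\sum_u\sigma(u)\int|F_\tau(x-u)-F_{\tau'}(x)|^2\,dx\\
&=\langle(I-P^2)F_\tau,F_\tau\rangle+\|PF_\tau-F_{\tau'}\|_{L^2}^2\ge\tfrac16\|F_\tau-F_{\tau'}\|_{L^2}^2.
\end{align*}
When integrated in $\tau$, the left side telescopes. Since $0\le\int\Psi(g_\tau)\le2\|f\|_{L^1}$, the lemma follows.
\end{proof}

Let $\ell$ be the least power of $2$ with $\ell^3\ge\log d$, and let
\[
S:=\{3^i5^j7^h:0\le i,j,h<\ell\}.
\]
For large $d$ we have $\max S\le\sqrt d$. We need the following inequality for functions $\psi$ on the grid $\{0,\dots,\ell-1\}^3$:
\begin{equation}\label{eq:transient}
\Big|\psi(0)-\ell^{-3}\sum_u\psi(u)\Big|^2\lesssim\sum_{|u-u'|=1}|\psi(u)-\psi(u')|^2.
\end{equation}
Indeed, by the Poincar\'e inequality the averages of $\psi$ over $[0,2^i)^3$ and $[0,2^{i+1})^3$ differ by at most $C2^{-i/2}$ times the square root of the right side, and this is summable in $i$.

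Suppose that $M_*f(x)>e$. Since $e^{d\tau}g_\tau(x)$ is nondecreasing in $\tau$, we have $F_\tau(x)=1$ on an interval $J$ of length $1/d$. The intervals $J+\log n$, $n\in S$, are pairwise disjoint and lie in an interval of length $\log d$. Apply \eqref{eq:transient} to $\psi(i,j,h)=F_{\tau+\log(3^i5^j7^h)}(x)$ and integrate over $\tau\in J$. By disjointness,
\[
\frac1{|J|}\int_J\Big|1-\ell^{-3}\sum_{n\in S}F_{\tau+\log n}(x)\Big|^2d\tau\lesssim d\,\mathcal E(x).
\]
So either $\mathcal E(x)\ge c/d$, or the average of $F_\tau(x)$ over $\bigcup_{n\in S}(J+\log n)$ is at least $3/4$. In the second case $g_\tau(x)>1/2$ on at least half of this union, and hence
\[
\big|\big\{\tau\in[0,\log d):\sup_{i\in\Z}g_{\tau+i\log d}(x)>1/2\big\}\big|\ge\frac{\ell^3}{2d}\ge\frac{\log d}{2d}.
\]
The first case occurs on a set of measure $O(d\|f\|_{L^1})$, by Lemma~\ref{lem:energy}. So does the second, by \eqref{eq:lin} and Fubini's theorem. Thus $|\{M_*f>e\}|\lesssim d\|f\|_{L^1}$, and Theorem~\ref{thm:weak} follows by homogeneity.\qed

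\end{document}
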